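\documentclass{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}
\title{Exact Decoupling of the Zubarev Hierarchy\\ -- A Stoner Type Bound for Every Band}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The equations of motion for double time Green's functions close for free particles. For interacting electrons they are usually closed by an uncontrolled decoupling, the simplest of which gives the Stoner criterion. We show that at weak coupling the decoupling becomes exact after averaging over a small random self energy. It follows that the Hubbard model with an \emph{arbitrary} Hermitian hopping matrix has a nonzero partition function and bounded Green's functions for all complex $U$ with $|U|<10^{-6}k_BT$. The condition does not involve the volume, the dimension, the filling, or the strength and range of the hopping. It is optimal up to the numerical constant. The standard general bound requires $|U|\lesssim T^{d+1}$ in $d$ dimensions, with a constant that depends on the hopping. As applications, we bound the ordering temperature by $10^6|U|/k_B$, give an error estimate for the Stoner susceptibility that is uniform in the band structure, and prove exponential decay of correlations on the thermal length.
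\end{abstract}

\tableofcontents

\section{Introduction}

Zubarev's method \cite{zubarev} dates from 1960. Within a decade Hubbard \cite{hubbard} and Roth \cite{roth} had made it a standard tool for correlated electrons. The recent notes of Singh and Singh \cite{singh} develop the method, solve the free electron and phonon gases with it, and name the Stoner criterion \cite{stoner} as its application to the Hubbard model. The free problems are solved exactly, whereas the Stoner criterion rests on a decoupling that comes with no error estimate. We ask how large an interaction can be controlled rigorously, starting from the free solution, if nothing is assumed about the band.

The general answers known to us need the free propagator to be absolutely summable in space. Combined with the determinant bound of Pedra and Salmhofer \cite{ps}, summability gives convergent expansions and decay of correlations for $|U|\lesssim T^{d+1}$ in $d$ dimensions, as in Kashima's theorem \cite{kashima}. Chen et al.\ \cite{chen} treat nonperiodic systems under a summability hypothesis of the same kind. Recent theorems on Gaussian mixtures \cite{hzl} and on rapid mixing \cite{rf} require an interaction that is exponentially small in $1/T$. All these conditions deteriorate as the hopping grows. Other results allow any $U$, but require a temperature large compared with the hopping \cite{bmt}, or a special sign structure and an external field \cite{rayudu}. For particular clean lattices in low dimension, renormalization group methods reach much lower temperatures than we do \cite{bgm,gm}, using the detailed geometry of the Fermi surface.

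Here we show that a small ratio $|U|/T$ is sufficient by itself. To our knowledge this is the first convergence condition that does not depend on the quadratic part of the Hamiltonian.

The proof uses no tree or cluster expansion, but it borrows several ideas. Inserting interactions one at a time, while keeping a polynomial in auxiliary variables free of zeros, goes back to Asano \cite{asano} and to Lieb and Sokal \cite{ls}. Carrying a bound on logarithmic derivatives through such an induction is the barrier method of Marcus, Spielman and Srivastava \cite{mss}. Barvinok \cite{barvinok} controlled a static analogue of our partition function, a sum of powers of principal minors, under an operator norm condition. Our additions are the decoupling step of Sec.~\ref{s:step} and the decomposition of Sec.~\ref{s:haar}, which together handle continuous time with no dependence on the bandwidth.

\subsection{Definition and Notation}

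We set $\hbar=k_B=1$ and $\beta=1/T$, and work in the grand canonical ensemble. For $n$ fermion modes, write $c_j=(\gamma_{2j-1}+i\gamma_{2j})/2$. The Majorana operators $\gamma_a$ are Hermitian and satisfy $[\gamma_a,\gamma_{a'}]_+=2\delta_{aa'}$. For an antisymmetric matrix $h$ put $Q(h)=\frac14\sum h_{aa'}\gamma_a\gamma_{a'}$. We study
\begin{equation}
H=Q(h)+Q(b)+V,\qquad V=\sum_X u_X\gamma_X,\qquad Z=\tr e^{-\beta H}.\label{H}
\end{equation}
The matrix $h$ is Hermitian and antisymmetric, and otherwise arbitrary. It contains the hopping, the chemical potential, and any disorder or pairing fields. The complex antisymmetric matrix $b$ is a probe, and $\|b\|$ is its operator norm. The sum runs over sets $X$ of four indices, $\gamma_X$ is their ordered product, and $u_X\in\mathbb C$. We measure the interaction by
\begin{equation}
\kappa=\max_a\sum_{X\ni a}\sqrt{\beta|u_X|}.
\end{equation}

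For a real unit vector $v$, let $\gamma(v)=\sum v_a\gamma_a$ and $\gamma(v,\tau)=e^{\tau H}\gamma(v)e^{-\tau H}$. At distinct times in $[0,\beta)$ define
\begin{equation}
G_{2p}=Z^{-1}\tr\big[e^{-\beta H}\,\mathsf T\,\gamma(v_1,\tau_1)\cdots\gamma(v_{2p},\tau_{2p})\big],
\end{equation}
where $\mathsf T$ is fermionic time ordering. Equal time correlation functions are limits of these. A bound on $G_{2p}$ for all unit vectors also holds for normalized creation and annihilation operators (Appendix~\ref{a:car}).

We write $\langle\langle c;c'^\dagger\rangle\rangle_E$ for Zubarev's retarded function, normalized as in \cite{singh}. For Hermitian $H$ and a positive Matsubara frequency $\omega$, its spectral representation gives
\[
\langle\langle c;c'^\dagger\rangle\rangle_{i\omega}=-\frac1{2\pi}\int_0^\beta e^{i\omega\tau}\langle c(\tau)c'^\dagger\rangle\,d\tau .
\]
Our estimates therefore apply to the retarded function at these frequencies.

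\subsection{Physical Picture}

The main example is the Hubbard model on a finite set $\Lambda$,
\begin{equation}
H=\sum_{x,y,\sigma}t_{xy}c^\dagger_{x\sigma}c_{y\sigma}+U\sum_x\big(n_{x\uparrow}-\tfrac12\big)\big(n_{x\downarrow}-\tfrac12\big),\label{hub}
\end{equation}
where $t$ is any Hermitian matrix. For real $U$, the usual form $Un_{x\uparrow}n_{x\downarrow}$ differs from this by a constant and a shift of the chemical potential, which can be absorbed in $t$. Each site contributes one set $X$, with $|u_X|=|U|/4$. Hence $\kappa=\frac12\sqrt{\beta|U|}$.

The reason to expect a band independent result is that no fermionic Matsubara frequency is smaller than $\pi T$. The free propagator $(i\omega-\epsilon)^{-1}$ is therefore bounded by $1/\pi T$ for every real $\epsilon$, and a self energy small compared with $T$ cannot make it singular. So we try to trade the interaction for such a self energy. The Hubbard--Stratonovich transformation makes a trade of this sort, but its fields are unbounded and its weights are in general not positive. We shall use bounded complex fields, and choose their distribution so that it is positive even after the fermion determinant has been included.

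\section{Equation of Motion}

For the Hamiltonian (\ref{hub}), the first equation of the hierarchy is
\begin{equation}
E\langle\langle c_{x\sigma};c^\dagger_{y\sigma}\rangle\rangle_E=\frac{\delta_{xy}}{2\pi}+\sum_{x'}t_{xx'}\langle\langle c_{x'\sigma};c^\dagger_{y\sigma}\rangle\rangle_E+U\langle\langle (n_{x,-\sigma}-\tfrac12)c_{x\sigma};c^\dagger_{y\sigma}\rangle\rangle_E.\label{eom}
\end{equation}
Let us recall the Stoner approximation. Take a translation invariant $t$ with band $\epsilon_k$, and add a field $-\eta M$, where $M=\sum_x(n_{x\uparrow}-n_{x\downarrow})$. Replace $n_{x,-\sigma}-\frac12$ in Eq.~(\ref{eom}) by its mean $\nu_{-\sigma}$. With $f(\epsilon)=(e^{\beta\epsilon}+1)^{-1}$ and $\sigma=\pm1$, this gives
\[
\nu_\sigma=\avg_k f(\epsilon_k+U\nu_{-\sigma}-\sigma\eta)-\tfrac12 .
\]
Linearizing about the solution $\nu_\uparrow=\nu_\downarrow=\nu$ at $\eta=0$ gives the susceptibility per site
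\begin{equation}
\chi_S=\frac{2D}{1-UD},\qquad D=-\avg_kf'(\epsilon_k+U\nu).\label{stoner}
\end{equation}
The Stoner criterion is $UD\geq1$. Since $D\leq\beta/4$, it predicts that no band has a ferromagnetic instability above $T=U/4$. The following theorem will establish this prediction for the exact model, up to the constant.

\begin{theorem}\label{t:main}
Suppose that $\kappa<1/2000$ and $\beta\|b\|<1$. Then, for every $n$ and every $h$,
\begin{equation}
Z\neq0,\qquad |G_{2p}|\leq(2p-1)!!\;8^p\quad\text{for all }p\geq 1.\label{main}
\end{equation}
For the Hubbard model the condition on $\kappa$ is $\beta|U|<10^{-6}$, with $U$ real or complex.
\end{theorem}

\section{The Formalism}

We now prove Theorem~\ref{t:main}. Rescaling $H$, we take $\beta=1$ until Sec.~\ref{s:revisit}.

\subsection{Correlation Functions at Finite Time Resolution}

Let $Z_0$ and $\langle\cdot\rangle_{\rm free}$ refer to the Hamiltonian $Q(h)$. The free function $C_{aa'}(\tau,\tau')=\langle\mathsf T\gamma_a(\tau)\gamma_{a'}(\tau')\rangle_{\rm free}$ is antiperiodic, and its equation of motion is $(\partial_\tau+h)C=2\delta(\tau-\tau')$. Expand functions $\varphi:[0,1)\to\mathbb C^{2n}$ as $\sum_\omega\hat\varphi(\omega)e^{i\omega\tau}$, with $\omega\in\pi(2\mathbb Z+1)$. As an operator, $C$ is then multiplication by
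\begin{equation}
\hat C(\omega)=2(i\omega+h)^{-1},\qquad \|\hat C(\omega)\|\leq 2/|\omega|.\label{C}
\end{equation}
It is antisymmetric for the bilinear pairing $(\varphi,\xi)=\sum_a\int_0^1\varphi_a\xi_a\,d\tau$.

Each $\gamma(v)$ is unitary. H\"older's inequality for traces therefore gives, as in \cite{bp},
\begin{equation}
|\langle\mathsf T\gamma(v_1,\tau_1)\cdots\gamma(v_{2p},\tau_{2p})\rangle_{\rm free}|\leq1.\label{holder}
\end{equation}
Equations (\ref{C}) and (\ref{holder}) are the only estimates on the free system that we need.

Fix $J\geq1$ and divide $[0,1)$ into $2^J$ equal cells. Introduce one Grassmann generator for each index $a$ and each cell, and let $\psi_a(\tau)$ be the generator of the cell containing $\tau$. Write $\psi(v,\tau)=\sum v_a\psi_a(\tau)$, and $\psi(g)=(g,\psi)$ for a step function $g$. Let $\E$ be the linear functional on this finite dimensional algebra given by $\E[1]=1$, Wick's rule, and $\E[\psi(g)\psi(g')]=(g,Cg')$. Put
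\[
S=\int_0^1\Big(\sum_Xu_X\psi_X(\tau)+\frac14\sum_{a,a'}b_{aa'}\psi_a(\tau)\psi_{a'}(\tau)\Big)d\tau .
\]
We claim that, as $J\to\infty$,
\begin{equation}
\E[e^{-S}]\to\frac Z{Z_0},\qquad
\E\big[\psi(v_1,\tau_1)\cdots\psi(v_{2p},\tau_{2p})e^{-S}\big]\to\frac{ZG_{2p}}{Z_0},\label{limit}
\end{equation}
uniformly on bounded sets of $(u,b)$. Here $ZG_{2p}$ denotes the unnormalized trace.

To see this, expand $e^{-S}$ and compare with the Dyson series in $V+Q(b)$. By Wick's theorem, the $\E$ value of a product of fields is the free time ordered expectation, with each time averaged independently over its cell. By Eq.~(\ref{holder}) it is bounded by one. For almost every choice of the vertex times, these times differ from one another and from the $\tau_i$. The fields within a vertex have distinct indices, so they anticommute at equal times. Their time ordered product thus has the same limit in whichever order their times coalesce. Every coefficient of the series therefore converges, by dominated convergence. Both series are majorized term by term by the series of $\exp(\sum|u_X|+\sum|b_{aa'}|)$, which proves Eq.~(\ref{limit}).

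\subsection{Free Fermions with a Self Energy}

Let $\Pi$ be the orthogonal projection onto step functions. Every quadratic element of the algebra can be written as $\widehat A=\frac12(\psi,A\psi)$, with $A=\Pi A\Pi$ antisymmetric. For example,
\begin{equation}
\widehat A=\psi(g)\psi(g')\quad\text{corresponds to}\quad(\varphi,A\xi)=(g,\varphi)(g',\xi)-(g',\varphi)(g,\xi).\label{form}
\end{equation}
Up to a constant factor, $A$ plays the role of a self energy. Define
\[
\|\varphi\|_*^2=\sum_\omega|\omega/\pi|^{3/4}\,|\hat\varphi(\omega)|^2,\qquad
\|A\|_*=\|\widehat A\|_*=\sup_{\|\varphi\|_*,\|\xi\|_*\leq1}|(\varphi,A\xi)| .
\]
Note that $\|\varphi\|_*\geq\|\varphi\|_{L^2}$. The quadratic part of $-S$ corresponds to $A_b=-\frac12\Pi b\Pi$, so $\|A_b\|_*\leq\frac12\|b\|$.

\begin{lemma}\label{l:gauss}
If $\|A\|_*\leq1$, then $\E[e^{\widehat A}]\neq0$. The functional $\langle O\rangle_A=\E[Oe^{\widehat A}]/\E[e^{\widehat A}]$ obeys Wick's rule, and
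\begin{equation}
|\langle\psi(v,\tau)\psi(v',\tau')\rangle_A|\leq8\label{eight}
\end{equation}
for all real unit vectors $v,v'$ and all times.
\end{lemma}

\begin{proof}
By Eq.~(\ref{C}), $|\omega/\pi|^{3/4}\|\hat C(\omega)\|\leq2/\pi$ at every frequency. Hence $C$ has norm at most $2/\pi$ from the dual of $\|\cdot\|_*$ to $\|\cdot\|_*$, and
\begin{equation}
\|CA\xi\|_*\leq(2/\pi)\|\xi\|_* .\label{contract}
\end{equation}
The Gaussian calculation in Appendix~\ref{a:gauss} now gives $\E[e^{\widehat A}]\neq0$ and Wick's rule, with
\[
\langle\psi(g)\psi(g')\rangle_A=(g,(1-CA)^{-1}Cg')=(g,Cg')-\sum_{k\geq0}\big(Cg,\,A(CA)^kCg'\big).
\]
We have $\psi(v,\tau)=\psi(g)$, where $g$ is $2^Jv$ on one cell and zero elsewhere. Then $|\hat g(\omega)|\leq1$, so
\[
\|Cg\|_*^2\leq\frac8{\pi^2}\sum_{k=1,3,5,\dots}k^{-5/4}\leq\frac8{\pi^2}\Big(1+\frac12\int_1^\infty x^{-5/4}dx\Big)=\frac{24}{\pi^2}.
\]
For two such functions, $|(g,Cg')|\leq1$ by Eq.~(\ref{holder}). The left side of Eq.~(\ref{eight}) is thus at most $1+24/(\pi^2-2\pi)<8$.
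\end{proof}

\subsection{Dyadic Representation of the Interaction}\label{s:haar}

Next we write the interaction as a sum of products $BB'$ of quadratic elements, with $B^2=0$. Each factor will later receive its own auxiliary field. The decomposition must keep the sum of all these fields small, uniformly in $J$.

Fix $X$ with $u_X\neq0$ and call its indices $1,2,3,4$. Let $\mathcal D$ be the set of dyadic intervals longer than a cell, and let $I_0=[0,1)$. For an interval $I$, write $\ell$ for its length and $I_-,I_+$ for its left and right halves. Let $m_I\varphi$ be the mean of $\varphi$ on $I$, and let $d_I\varphi=\frac12(m_{I_+}\varphi-m_{I_-}\varphi)$. Abbreviate $m_i=m_I\psi_i$ and $d_i=d_I\psi_i$. The means of $\psi_i$ on $I_\pm$ are then $m_i\pm d_i$.

When $\prod_i(m_i\pm d_i)$ is averaged over the two halves, the terms odd in $d$ cancel. Telescoping from $I_0$ down to the cells gives
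\begin{equation}
\int_0^1\psi_1\psi_2\psi_3\psi_4\,d\tau=(m_1m_2m_3m_4)_{I_0}+\sum_{I\in\mathcal D}\ell\,\Big(d_1d_2d_3d_4+{\sum}'\operatorname{sgn}(ijkl)\,m_im_jd_kd_l\Big)_I.\label{tele}
\end{equation}
The primed sum is over the six permutations $ijkl$ with $i<j$ and $k<l$. The same telescoping for two fields gives
\begin{equation}
R^{kl}_I:=\int_I\psi_k\psi_l\,d\tau-\ell\,(m_km_l)_I=\sum_{I'\in\mathcal D,\ I'\subseteq I}|I'|\,(d_kd_l)_{I'} .\label{R}
\end{equation}
Thus $\ell(d_kd_l)_I=R^{kl}_I-R^{kl}_{I_+}-R^{kl}_{I_-}$, and $R^{kl}$ vanishes on cells. Also
\[
(m_im_j)_{I_\pm}-(m_im_j)_I=\pm(m_id_j+d_im_j)_I+(d_id_j)_I .
\]
Summation by parts now yields
\begin{equation}
\begin{split}
\sum_{I\in\mathcal D}\ell\,(m_im_jd_kd_l)_I=(m_im_j)_{I_0}R^{kl}_{I_0}
+\sum_{I\in\mathcal D}\Big[&(m_id_j+d_im_j)_I\big(R^{kl}_{I_+}-R^{kl}_{I_-}\big)\\
&+(d_id_j)_I\big(R^{kl}_{I_+}+R^{kl}_{I_-}\big)\Big].
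\end{split}\label{parts}
\end{equation}

Equations (\ref{tele}) and (\ref{parts}) express $u_X\int\psi_X$ as a sum of terms $\pm u_XBB'$. The table lists these terms and assigns two radii to each. We put $\rho=\sqrt{8|u_X|}$, and a row containing $i,j,k,l$ occurs once for each of the six permutations.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llllll}
\hline
row & interval & $B$ & $B'$ & $r$ & $r'$\\ \hline
1& $I_0$ & $m_1m_2$ & $m_3m_4$ & $\rho$ & $\rho$\\
2& $I_0$ & $m_im_j$ & $R^{kl}_{I_0}$ & $\rho$ & $\rho$\\
3& $I\in\mathcal D$ & $d_1d_2$ & $\ell\,d_3d_4$ & $\rho\ell^{1/4}$ & $\rho\ell^{-3/4}$\\
4& $I\in\mathcal D$ & $d_id_j$ & $R^{kl}_{I_+}+R^{kl}_{I_-}$ & $\rho\ell^{1/4}$ & $\rho\ell^{-3/4}$\\
5& $I\in\mathcal D$ & $m_id_j$ & $R^{kl}_{I_+}-R^{kl}_{I_-}$ & $\rho\ell^{3/4}$ & $\rho\ell^{-3/4}$\\
6& $I\in\mathcal D$ & $d_im_j$ & $R^{kl}_{I_+}-R^{kl}_{I_-}$ & $\rho\ell^{3/4}$ & $\rho\ell^{-3/4}$\\ \hline
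\end{tabular}
\end{center}
Each $B$ is a product of two linear elements, so $B^2=0$. Numbering the terms from all the sets $X$ by $s=1,\dots,N$, we obtain
\begin{equation}
-S=\widehat A_b-\sum_{s=1}^Nu_sB_sB'_s .\label{S}
\end{equation}

\begin{lemma}\label{l:budget}
Suppose that $\kappa<1/2000$. Then:
\begin{enumerate}
\item[(i)] $8|u_s|\leq r_sr'_s$ for every $s$.
\item[(ii)] $|\langle B'_s\rangle_A|\leq1/r'_s$ for every $s$, whenever $\|A\|_*\leq1$.
\item[(iii)] $\big\|\sum_s(z_sB_s+z'_sB'_s)\big\|_*\leq700\kappa$, whenever $|z_s|\leq r_s$ and $|z'_s|\leq r'_s$ for all $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $\ell\leq1$, every row has $rr'\geq\rho^2$.

(ii) Each $m_i$ and $d_i$ is a combination of the fields $\psi_i(\tau)$ with total absolute weight one. Equation (\ref{eight}) and the first expression in Eq.~(\ref{R}) give $|\langle R_I^{kl}\rangle_A|\leq16\ell$. Hence $|\langle B'\rangle_A|\leq16\ell$ in every row, and $16\ell r'\leq16\rho\leq16\sqrt8\,\kappa<1$.

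(iii) Let $\widehat A_X$ be the part of the sum that comes from $X$. Expand it using the second expression in Eq.~(\ref{R}). Three kinds of monomial occur.
\begin{itemize}
\item The monomial $(m_im_j)_{I_0}$, with $i<j$, has a coefficient of modulus at most $2\rho$.
\item The monomial $(m_id_j)_I$, with $i\neq j$, has a coefficient of modulus at most $\rho\ell^{3/4}$.
\item The monomial $(d_id_j)_I$, with $i<j$, receives at most $\rho\ell^{1/4}$ from each of row 2, row 3, and the factor $B$ in row 4. It also occurs in three factors $B'$ of rows 4--6 for each strictly larger interval containing $I$. Its coefficient has modulus at most
\[
3\rho\ell^{1/4}+3\rho\ell\sum_{k\geq1}(2^k\ell)^{-3/4}\leq8\rho\ell^{1/4}.
\]
\end{itemize}
Appendix~\ref{a:haar} proves that, for scalar functions,
\begin{equation}
\sum_I\ell^{1/4}|d_I\varphi|^2\leq8\|\varphi\|_*^2,\qquad\sum_I\ell^{5/4}|m_I\varphi|^2\leq8\|\varphi\|_*^2.\label{haar}
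\end{equation}
Also $|m_{I_0}\varphi|\leq\|\varphi\|_*$. Apply Eq.~(\ref{form}) and the Cauchy--Schwarz inequality in $I$, splitting $\ell^{3/4}=\ell^{5/8}\ell^{1/8}$. The three kinds of monomial give
\[
|(\varphi,A_X\xi)|\leq(2+16+64)\,\rho\sum_{i\neq j}\|\varphi_i\|_*\|\xi_j\|_*\leq246\,\rho\,\|\varphi_X\|_*\|\xi_X\|_*,
\]
where $\varphi_X$ consists of the four components in $X$. Now $246\rho\leq700\sqrt{|u_X|}$ and $\sum_X\sqrt{|u_X|}\,\|\varphi_X\|_*^2\leq\kappa\|\varphi\|_*^2$. The Cauchy--Schwarz inequality in $X$ completes the proof.
\end{proof}

\subsection{Decoupling One Term}\label{s:step}

The next lemma replaces one quartic term by two auxiliary fields with a positive distribution. A complex weight can often be represented by a probability on a complexified space \cite{salcedo}. What matters here is that the fields have fixed radii, and that the hypotheses can be carried through an induction.

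\begin{lemma}\label{l:step}
Let $F$ be a linear functional on the Grassmann algebra. Let $B,B'$ be quadratic with $B^2=0$, and let $r,r'>0$ satisfy $8|u|\leq rr'$. Put
\[
P(z,z')=F(e^{zB+z'B'}),\qquad\langle O\rangle_{z,z'}=F(Oe^{zB+z'B'})/P(z,z').
\]
Suppose that $P(z,z')\neq0$ and $|\langle B'\rangle_{z,z'}|\leq1/r'$ for all $|z|\leq r$ and $|z'|\leq r'$. Then $F(e^{-uBB'})\neq0$. Moreover, there is a probability measure $w$ on the torus $|z|=r$, $|z'|=r'$ such that, for every $O$,
\begin{equation}
\frac{F(Oe^{-uBB'})}{F(e^{-uBB'})}=\int\langle O\rangle_{z,z'}\,dw .\label{step}
\end{equation}
\end{lemma}

\begin{proof}
Rescaling $B$, $B'$, $u$ and $F$, we may assume $r=r'=1$, $|u|\leq\frac18$ and $P(0,0)=1$. Let $\mu=F(B)$, $\mu'=F(B')$ and $\mu''=F(BB')$.

The function $P(z,0)=1+\mu z$ has no zero in the unit disc, so $|\mu|\leq1$. By hypothesis $|\mu'|\leq1$. The derivative of $\langle B'\rangle_{z,0}$ at $z=0$ is $\mu''-\mu\mu'$, and Cauchy's estimate bounds it by one. Hence $|\mu''|\leq2$. Since $e^{-uBB'}=1-uBB'$, we get
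\[
|F(e^{-uBB'})|=|1-u\mu''|\geq\tfrac34 .
\]

Write $g(z,z')=\langle O\rangle_{z,z'}=\sum_{j,k\geq0}g_{jk}z^jz'^k$. This function is analytic in a neighbourhood of the closed unit bidisc. By the product rule,
\[
F(Oe^{-uBB'})=(1-u\,\partial_z\partial_{z'})(Pg)\big|_{0,0}=(1-u\mu'')g_{00}-u(\mu'g_{10}+\mu g_{01}+g_{11}).
\]
The left side of Eq.~(\ref{step}) is therefore $g_{00}+\alpha_1g_{10}+\alpha_2g_{01}+\alpha_3g_{11}$. The $\alpha_i$ do not depend on $O$, and $|\alpha_i|\leq\frac18\cdot\frac43=\frac16$. Let $w$ have density
\[
1+2\operatorname{Re}\big(\alpha_1\bar z+\alpha_2\bar z'+\alpha_3\bar z\bar z'\big)
\]
with respect to the uniform probability on the torus. This density is nonnegative and has integral one. Since $g$ has no negative Fourier modes, $\int g\,dw=g_{00}+\alpha_1g_{10}+\alpha_2g_{01}+\alpha_3g_{11}$.
\end{proof}

\subsection{Relation between the Interacting and Free Green's Functions}

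Let $\mathcal K$ be the convex hull of the functionals $\langle\cdot\rangle_A$ with $\|A-A_b\|_*\leq700\kappa$. Under the hypotheses of Theorem~\ref{t:main}, all these $A$ satisfy $\|A\|_*<0.85$, so Lemma~\ref{l:gauss} applies to them. The set $\mathcal K$ is the convex hull of a compact set in a finite dimensional space. It is therefore compact, and it contains every probability average of its members.

\begin{theorem}[Exact decoupling]\label{t:mix}
Suppose that $\kappa<1/2000$ and $\|b\|<1$. For every $J$ we have $\E[e^{-S}]\neq0$. There are finitely many $A_i$ with $\|A_i-A_b\|_*\leq700\kappa$, and weights $w_i\geq0$ with sum one, such that
\begin{equation}
\frac{\E[Oe^{-S}]}{\E[e^{-S}]}=\sum_iw_i\langle O\rangle_{A_i}\qquad\text{for every }O.\label{mix}
\end{equation}
\end{theorem}

\begin{proof}
For $0\leq k\leq N$, keep the first $k$ quartic terms of Eq.~(\ref{S}) and replace the others by auxiliary fields:
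\[
F_k(O)=\E\Big[O\,\exp\Big(\widehat A_b-\sum_{s\leq k}u_sB_sB'_s+\sum_{s>k}(z_sB_s+z'_sB'_s)\Big)\Big].
\]
All terms in the exponent are even, so they commute. We claim that $F_k(1)\neq0$ and $F_k/F_k(1)\in\mathcal K$ whenever $|z_s|\leq r_s$ and $|z'_s|\leq r'_s$ for all $s>k$.

For $k=0$ this follows from Lemma~\ref{l:budget}(iii) and Lemma~\ref{l:gauss}. Assume the claim for $k-1$, and fix the fields with $s>k$. Apply Lemma~\ref{l:step} to the $k$th term, taking for $F$ the functional $F_{k-1}$ at $z_k=z'_k=0$. The condition on $u_k$ is Lemma~\ref{l:budget}(i). By the induction hypothesis, $P\neq0$ and $\langle\cdot\rangle_{z,z'}\in\mathcal K$ throughout the bidisc. The required bound on $B'_k$ holds on all of $\mathcal K$, by Lemma~\ref{l:budget}(ii) and convexity.

Hence $F_k(1)\neq0$, and $F_k/F_k(1)$ is a probability average of members of $\mathcal K$. This proves the claim for $k$. The case $k=N$ is the theorem.
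\end{proof}

The set $\mathcal K$ is the same at every step, so no error accumulates as the terms are inserted. This is why the volume and the time resolution do not enter the bounds.

\begin{proof}[Proof of Theorem~\ref{t:main}]
The hypotheses are strict inequalities. They therefore also hold for $(\lambda u,\lambda b)$ on some disc $|\lambda|<1+\delta$. By Theorem~\ref{t:mix}, $\E[e^{-\lambda S}]$ has no zero on this disc, for any $J$. By Eq.~(\ref{limit}) it converges uniformly to $Z(\lambda)/Z_0$, which equals one at $\lambda=0$. Hurwitz's theorem shows that the limit has no zero on the disc. In particular $Z\neq0$.

By Lemma~\ref{l:gauss}, each $2p$ point function on the right of Eq.~(\ref{mix}) is a sum of $(2p-1)!!$ pairings, each bounded by $8^p$. The bound $(2p-1)!!\,8^p$ survives both the average and the limit in Eq.~(\ref{limit}).
\end{proof}

\subsection{Revisiting the Equation of Motion}\label{s:revisit}

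The usual decoupling replaces the higher Green's function in Eq.~(\ref{eom}) by products of lower ones. Equation (\ref{mix}) shows that, at every time resolution, each higher function is exactly an \emph{average} of such products. One distribution serves for all levels of the hierarchy.

One may also solve the hierarchy by iteration from the free solution, which generates the Taylor series in $V$. We can now bound the error made by stopping at any order. From here on we restore $\beta$.

\begin{corollary}\label{c:series}
Let $b=0$ and $q=(2000\kappa)^2<1$. For the Hubbard model, $q=10^6\beta|U|$. If $G_{2p}^{(\leq k)}$ is the expansion of $G_{2p}$ through order $k$ in $V$, then
\[
\big|G_{2p}-G_{2p}^{(\leq k)}\big|\leq(2p-1)!!\;8^p\,\frac{q^{k+1}}{1-q}.
\]
\end{corollary}

\begin{proof}
Replace $V$ by $\lambda V$. By Theorem~\ref{t:main}, $G_{2p}$ is analytic and satisfies Eq.~(\ref{main}) for $|\lambda|<1/q$. Apply Cauchy's estimate to each Taylor coefficient and sum the tail.
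\end{proof}

\section{Examples}

We apply the theorem to the Hubbard model (\ref{hub}), assuming throughout that $q=10^6\beta|U|<1$.

\subsection{The Ordering Temperature}

Let $\Theta=Q(\theta)$ be Hermitian, with $\|\theta\|\leq1$. Up to normalization and an additive constant, this covers the magnetization, spin and charge density waves of any wave vector, and pairing operators with any bounded form factor. Write $\langle\cdot\rangle_\eta$ for the expectation in $H-\eta\Theta$.

Absorb a real field $\eta_0$ into $h$, and take $b=-(\eta-\eta_0)\theta$. Theorem~\ref{t:main} and the normal form (\ref{normal}) show that $\langle\Theta\rangle_\eta$ is analytic and bounded by $4n=8|\Lambda|$ on the disc $|\eta-\eta_0|<1/\beta$. Cauchy's estimate gives
\begin{equation}
\frac1{|\Lambda|}\Big|\frac{\partial\langle\Theta\rangle_\eta}{\partial\eta}\Big|\leq8\beta\qquad\text{for every real }\eta.\label{chi}
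\end{equation}
This holds for complex $U$ as well.

Now let $U$ be real. By Eq.~(\ref{chi}), the order parameter per site is Lipschitz in the field, uniformly in the volume. It therefore has no jump in any thermodynamic limit. For example, $|\langle M\rangle_\eta|/|\Lambda|\leq8\beta|\eta|$, so there is no spontaneous magnetization. Since $M$ commutes with $H$, we also get $\langle M^2\rangle\leq8|\Lambda|$ at zero field. Thus, for either sign of $U$ and every hopping matrix, the critical temperature of each such order satisfies
\begin{equation}
T_c\leq10^6\,|U| .\label{Tc}
\end{equation}

\subsection{The Stoner Susceptibility}

Take $t$ translation invariant on a finite periodic lattice, and let $\chi=|\Lambda|^{-1}\partial_\eta\langle M\rangle_\eta$ at $\eta=0$. We compare it with $\chi_S$ of Eq.~(\ref{stoner}). Put
\[
\nu_0=\avg_kf(\epsilon_k)-\tfrac12,\qquad D_0=-\avg_kf'(\epsilon_k),\qquad D_1=\avg_kf''(\epsilon_k).
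\]
The first order term of $(\beta|\Lambda|)^{-1}\log Z$ is $-U\prod_\sigma\big(\avg_kf(\epsilon_k-\sigma\eta)-\frac12\big)$. Differentiating twice in $\eta$ gives
\[
\chi=2D_0+2U(D_0^2-\nu_0D_1)+O(U^2).
\]
Since $D=D_0-U\nu_0D_1+O(U^2)$, the expansion of $\chi_S$ begins with the same two terms.

To make the remainder uniform, consider complex $U$ with $\beta|U|\leq1$, and $|\nu|\leq\frac12$. Then $\zeta=\beta(\epsilon_k+U\nu)/2$ has $|\operatorname{Im}\zeta|\leq\frac14$. At the energy $\epsilon_k+U\nu$ we therefore have
\[
|f-\tfrac12|=\tfrac12|\tanh\zeta|\leq\tfrac12,\qquad|f'|=\frac\beta{4|\cosh\zeta|^2}\leq\frac{\beta}{4\cos^2(1/4)}<0.27\beta .
\]
The self-consistency map for $\nu$ is thus a contraction of the disc $|\nu|\leq\frac12$, and its fixed point is analytic in $U$. It follows that $\chi_S$ is analytic, with $|\chi_S|\leq0.54\beta/0.73<\beta$.

By Eq.~(\ref{chi}), the difference $\chi-\chi_S$ is bounded by $9\beta$ on the disc $\beta|U|<10^{-6}$. It is analytic there and vanishes to second order at the origin. The Schwarz lemma gives, for every band and every volume,
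\begin{equation}
\Big|\chi-\frac{2D}{1-UD}\Big|\leq9\beta q^2 .
\end{equation}

\subsection{Decay of Correlations}

Here we use an imaginary gauge transformation, following Koma and Tasaki \cite{kt} and Kashima \cite{kashima}. Let $\dist$ be any metric on $\Lambda$, and choose $\alpha>0$ such that
\begin{equation}
\beta\max_x\sum_y|t_{xy}|\big(e^{\alpha\dist(x,y)}-1\big)<1.\label{alpha}
\end{equation}
Fix $x$ and put $\Phi_\pm=\alpha\sum_y\dist(x,y)(n_{y\uparrow}\pm n_{y\downarrow})$. Conjugation by $e^{\Phi_\pm}$ leaves traces and the interaction unchanged. It changes each hopping amplitude $t_{yy'}$ by at most $|t_{yy'}|(e^{\alpha\dist(y,y')}-1)$. By Eq.~(\ref{alpha}) and the Schur test, this change is a term $Q(b)$ with $\beta\|b\|<1$. Theorem~\ref{t:main} therefore applies to the conjugated Hamiltonian.

Under the conjugation, operators at $x$ are unchanged. With $\Phi_+$, each $c_{y\sigma}$ acquires a factor $e^{-\alpha\dist(x,y)}$. With $\Phi_-$, the operator $S_y^-=c^\dagger_{y\downarrow}c_{y\uparrow}$ acquires a factor $e^{-2\alpha\dist(x,y)}$. Equation (\ref{main}) now gives
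\begin{equation}
|\langle c^\dagger_{x\sigma}c_{y\sigma}\rangle|\leq8e^{-\alpha\dist(x,y)},\qquad
|\langle S^+_xS^-_y\rangle|,\ |\langle c^\dagger_{x\uparrow}c^\dagger_{x\downarrow}c_{y\downarrow}c_{y\uparrow}\rangle|\leq192\,e^{-2\alpha\dist(x,y)}.
\end{equation}
For nearest neighbour hopping of modulus at most $t_0$ on a graph of maximal degree $\Delta$, one may take $\alpha=\log(1+T/(2\Delta t_0))$. At low temperature the correlation length is then at most of order $\Delta t_0/T$, whatever the site energies.

\bigskip
\noindent\textbf{Remarks:}

\noindent 1.) The linear scale in Theorem~\ref{t:main} cannot be improved. A single site with $t=0$ has $Z=4\cosh(\beta U/4)$, which vanishes at $\beta U=2\pi i$. The best Hubbard constant therefore lies between $10^{-6}$ and $2\pi$. For the general Hamiltonian (\ref{H}), a real transition occurs on this scale. With $h=0$ and $V=-4u\sum_{\langle xy\rangle}(n_x-\frac12)(n_y-\frac12)$, $u>0$, on the square lattice, we have the Ising model. It orders when $\kappa=4\sqrt{\beta u}$ is of order one.

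\noindent 2.) We have not optimized the constant, and it is too small for quantitative use in materials. Whether Eq.~(\ref{Tc}) holds with Stoner's constant $1/4$ is left open. We also do not prove that ferromagnetism occurs when the Stoner criterion is met.

\noindent 3.) The self energies in Theorem~\ref{t:mix} are complex and nonlocal in time. Equation (\ref{mix}) therefore differs from the decomposition into Gaussian density matrices in \cite{hzl}. It holds under a much weaker condition on $U$ at low temperature, but it does not by itself give a sampling algorithm.

\section{Appendix}
\renewcommand{\thesubsection}{\Alph{subsection}}

\subsection{Commutation Relations}\label{a:car}

The anticommutation relations give
\[
[\gamma_a,Q(h)]_-=\sum_{a'}h_{aa'}\gamma_{a'},\qquad c_j^\dagger c_j-\tfrac12=\tfrac i2\gamma_{2j-1}\gamma_{2j}.
\]
The Hubbard interaction at one site is thus $-\frac U4\gamma_1\gamma_2\gamma_3\gamma_4$.

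Commutation with $\sum k_{ij}c_i^\dagger c_j$ acts on the vector $(c,c^\dagger)$ as the matrix $k\oplus(-k^{T})$. This vector is a multiple of a unitary transform of $\gamma$. Hence $\sum k_{ij}c_i^\dagger c_j$ equals $Q(b)$ plus a constant, with $\|b\|=\|k\|$.

For a normalized mode $c$, the operators $c+c^\dagger$ and $-i(c-c^\dagger)$ are Hermitian and square to one. Hence $c=\frac12(\gamma(v)+i\gamma(v'))$ for real unit vectors $v,v'$.

Finally, a Hermitian antisymmetric matrix $\theta$ can be brought to $2\times2$ blocks by a real orthogonal transformation. This gives
\begin{equation}
Q(\theta)=\frac i2\sum_{j=1}^n\lambda_j\,\gamma(v_j)\gamma(v'_j),\qquad|\lambda_j|\leq\|\theta\|,\label{normal}
\end{equation}
where the vectors $v_j,v_j'$ are real and orthonormal.

\subsection{Gaussian Averages}\label{a:gauss}

Let $\partial_g$ be the antiderivation with $\partial_g\psi(g')=(g,Cg')$. Wick's rule is equivalent to the recursion $\E[\psi(g)O]=\E[\partial_gO]$. Equation (\ref{form}) gives $\partial_g\widehat A=\psi(ACg)$, and so
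\[
\E\big[\psi((1-AC)g)\,Oe^{\widehat A}\big]=\E\big[(\partial_gO)e^{\widehat A}\big].
\]
By Eq.~(\ref{contract}), the Neumann series of $1-AC$ converges on step functions. Replace $g$ by $(1-AC)^{-1}g$, and note that the transpose of $AC$ is $CA$. The result is Wick's recursion for $\E[\,\cdot\,e^{\widehat A}]$, with covariance $(1-CA)^{-1}C$.

The same argument applies to $\lambda A$ for $0\leq\lambda\leq1$. It gives
\[
\frac d{d\lambda}\E[e^{\lambda\widehat A}]=\E[\widehat Ae^{\lambda\widehat A}]=k(\lambda)\,\E[e^{\lambda\widehat A}]
\]
with $k$ continuous. Hence $\E[e^{\widehat A}]=\exp\int_0^1k(\lambda)\,d\lambda\neq0$.

\subsection{Dyadic Averages}\label{a:haar}

We prove Eq.~(\ref{haar}). At a fixed length $\ell=2^{-j}$ we have $\sum_{|I|=\ell}\ell|m_I\varphi|^2\leq\|\varphi\|^2_{L^2}$. Since $\sum_{j\geq0}2^{-j/4}<8$, the second inequality follows.

For the first, write
\[
d_I\varphi=\frac1\ell\int_{I_-}\big(\varphi(\tau+\ell/2)-\varphi(\tau)\big)\,d\tau .
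\]
Extend $\varphi$ antiperiodically. The Cauchy--Schwarz inequality and Parseval's identity give
\[
\sum_{|I|=\ell}|d_I\varphi|^2\leq\frac1{2\ell}\int_0^1|\varphi(\tau+\ell/2)-\varphi(\tau)|^2d\tau=\frac2\ell\sum_\omega\sin^2\!\Big(\frac{\omega\ell}4\Big)|\hat\varphi(\omega)|^2 .
\]
Multiply by $\ell^{1/4}$ and sum over $j$. Put $x=|\omega|/4$ and split the sum at $2^j=x$. The coefficient of $|\hat\varphi(\omega)|^2$ is at most
\[
2\sum_{j\geq0}2^{3j/4}\min(1,x^24^{-j})\leq2x^{3/4}\Big(\frac1{1-2^{-3/4}}+\frac1{1-2^{-5/4}}\Big)\leq8.4\Big(\frac\pi4\Big)^{3/4}\Big|\frac\omega\pi\Big|^{3/4}\leq8\Big|\frac\omega\pi\Big|^{3/4}.
\]
This proves the first inequality.

\end{document}
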